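\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^N}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\hA}{\widehat A}
\newcommand{\hI}{\widehat I}
\newcommand{\hK}{\widehat K}
\newcommand{\hG}{\widehat G}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title[Nonlocal scalar field equations with competing powers]{Nonlocal scalar field equations with competing powers: global uniqueness and nondegeneracy of positive solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

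\begin{abstract}
We prove that the equation
$$(-\Delta)^su+\eps u=u^{p-1}-u^{q-1}\quad\text{in }\Rn$$
has exactly one positive finite energy solution up to translations, for all $s\in(0,1)$, $N>2s$, $q>p>2$ and every $\eps$ in the existence range $(0,\eps_*)$. The solution is nondegenerate and has Morse index one. No smallness or minimality is assumed, and the same holds for a class of bistable nonlinearities. The linearized potential need not be monotone, so the oscillation theory of Frank, Lenzmann and Silvestre does not apply. We prove an oscillation theorem which uses only the sign pattern of the potential and stability in the first angular sector. It rests on a four-point inequality for Green functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper is about the nonlocal scalar field equation
\begin{equation}\tag{$\mathcal P_\eps$}\label{P}
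\left\{\begin{aligned}
(-\Delta)^su+\eps u&=u^{p-1}-u^{q-1}\quad\text{in }\Rn,\\
u>0,\quad u&\in H^s(\Rn)\cap L^q(\Rn),
\end{aligned}\right.
\end{equation}
where $s\in(0,1)$, $N>2s$, $q>p>2$ and $\eps>0$. It contains the fractional cubic--quintic Schr\"odinger equation ($p=4$, $q=6$) and, after scaling, the stationary fractional Nagumo equation ($p=3$, $q=4$). For $s=1$, uniqueness is due to Serrin and Tang \cite{ST}; see Lewin and Rota Nodari \cite{LRN} for nondegeneracy. Both proofs are ODE arguments.

For $s<1$, Bhakta and Mukherjee \cite{BM} showed that solutions are radial and decreasing about a point, and that they exist exactly when
$$\eps<\eps_*:=\max_{t>0}\Big(\frac2pt^{p-2}-\frac2qt^{q-2}\Big).$$
They also proved that, for small $\eps$, the ground state is unique near its limit profile if $p<2^*:=\frac{2N}{N-2s}$, or if $p=2^*$ and $N>4s$.

The nonperturbative theory begins with Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS}. They proved uniqueness and nondegeneracy of ground states for a pure power, and posed the extension to other nonlinearities as an open problem. Li and Song \cite{LS} treat ground states for certain convex nonlinearities. For $N=1$, uniqueness among all positive solutions was obtained by Fall and Weth \cite{FW} in the quadratic case, and by Jiang, Zeng and Zhou \cite{JZZ} under a concavity condition. In all these results the nonlinearity divided by $u$ is increasing, which excludes \eqref{P}.

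Our aims are:
\begin{itemize}
\item to prove an oscillation theorem for potentials which are not monotone;
\item to show that every solution of \eqref{P} is nondegenerate and has Morse index one;
\item to deduce uniqueness for all values of the parameters.
\end{itemize}

\begin{theorem}\label{t:main}
Let $s\in(0,1)$, $N>2s$, $q>p>2$ and $0<\eps<\eps_*$. Then \eqref{P} has exactly one radial solution $u_\eps$, and every solution is a translate of $u_\eps$. The operator
$$L=(-\Delta)^s+\eps-(p-1)u_\eps^{p-2}+(q-1)u_\eps^{q-2}$$
on $L^2(\Rn)$ has exactly one negative eigenvalue, and
$\ker L=\operatorname{span}\{\partial_1u_\eps,\dots,\partial_Nu_\eps\}$.
The map $\eps\mapsto u_\eps$ is of class $C^1$ from $(0,\eps_*)$ to $H^s(\Rn)$.
\end{theorem}

In particular, every solution is a ground state. Theorem \ref{t:main} contains the local uniqueness results \cite[Theorems 1.4 and 1.7]{BM}.

\subsection{Bistable nonlinearities}
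Theorem \ref{t:main} follows from a result on
\begin{equation}\label{e:f}
(-\Delta)^su=f(u)\quad\text{in }\Rn .
\end{equation}
Let $f\in C^{1,\gamma}([0,\beta])$ with $\gamma\in(0,1)$, and put
$$F(t)=\int_0^tf,\qquad g(t)=\frac{f(t)}t,\qquad\psi(t)=tf'(t)-f(t),\qquad\eps=-f'(0).$$
We assume that there are $0<\alpha<\theta<\beta$ such that
\begin{itemize}
\item[(f1)] $f(0)=f(\beta)=0$, $\eps>0$, $f<0$ on $(0,\alpha)$ and $f>0$ on $(\alpha,\beta)$;
\item[(f2)] $\psi>0$ on $(0,\theta)$, $\psi\le0$ on $[\theta,\beta]$, and $f/\psi$ is strictly increasing on $(0,\theta)$;
\item[(f3)] the set $\{f'>0\}$ is an interval.
\end{itemize}
The monotonicity of $f/\psi$ is the condition familiar from \cite{ST,LS}. It is not required in the defocusing range $[\theta,\beta]$.

\begin{definition}
A {\em decreasing solution} of \eqref{e:f} is a nonzero weak solution $u\in H^s(\Rn)$ which is radial and nonincreasing, with $0\le u\le\beta$.
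\end{definition}

\begin{theorem}\label{t:gen}
Let $s\in(0,1)$, $N>2s$, and assume {\rm(f1)--(f3)}. Then \eqref{e:f} has exactly one decreasing solution $u$ if $F(\beta)>0$, and none otherwise. The operator $(-\Delta)^s-f'(u)$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1u,\dots,\partial_Nu$.
\end{theorem}

\subsection{Oscillation without monotonicity}
The key linear result of \cite{FLS} says that the second radial eigenfunction of $(-\Delta)^s+V$ changes sign once if $V$ is radially nondecreasing. Some hypothesis on $V$ is to be expected: on an interval, Andrews and Chen \cite{AC} found a potential whose second eigenfunction changes sign twice. For \eqref{P}, the potential $-f'(u)$ can be positive near the origin and near infinity, and negative on an annulus. The next result covers this situation.

\begin{theorem}\label{t:osc}
Let $s\in(0,1)$, $N>2s$, and let $V\in L^\infty(\Rn)$ be radial with $\liminf_{r\to\infty}V>0$. Assume that
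\begin{itemize}
\item[(i)] $V\le0$ on an interval $(R_1,R_2)$ of radii, and $V\ge0$ elsewhere;
\item[(ii)] $(-\Delta)^s+V\ge0$ on functions of the form $x_1v(|x|)$;
\item[(iii)] $(-\Delta)^s+V$ has at most one negative eigenvalue on radial functions.
\end{itemize}
Then every radial $L^2$ solution of $(-\Delta)^sw+Vw=0$ changes sign at most once.
\end{theorem}

Condition (ii) is automatic at a decreasing solution, by translation invariance. Theorem \ref{t:osc} gives nondegeneracy at Morse index one through the test functions $u$ and $x\cdot\nabla u$, as in \cite{Kw,FL,FLS}. To exclude a higher index, we raise the potential until the second radial eigenvalue vanishes. The perturbation is chosen by a fixed point argument, so that a Poho\v zaev function controls its effect.

\begin{remark}
The proofs use neither a continuation in $s$ nor the uniqueness theorem for $s=1$. We do not treat the case $\eps=0$, or the case $N=1$, $s\ge1/2$.
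\end{remark}

Section 2 collects preliminaries. Section 3 proves the four-point inequality, and Section 4 proves Theorem \ref{t:osc}. Section 5 determines the Morse index and the kernel. Theorems \ref{t:gen} and \ref{t:main} are proved in Sections 6 and 7.

\medskip
{\bf Notations}: We identify radial functions with functions of $r=|x|$. We put $d\nu=r^{N-1}dr$ and normalize Lebesgue measure so that $\int w=\int_0^\infty w\,d\nu$ for radial $w$. We write $A=(-\Delta)^s$ on $\Rn$, $\E$ for its bilinear form, and $\E(v)=\E(v,v)$. A hat indicates dimension $N+2$: thus $\hA$ is $(-\Delta)^s$ on radial functions in $\R^{N+2}$, and $\hI=\hA^{-1}$ is the Riesz potential there. Finally $w=w^+-w^-$, and sign changes are counted in $r\in(0,\infty)$.

\section{Preliminaries}

We use the standard estimates of \cite{Si,RS}. If $w$ and $Aw$ are bounded, then $w$ is H\"older continuous. Where $Aw$ is also H\"older continuous, $w$ is of class $C^{2s+\delta}$ for some $\delta>0$, and $Aw$ is given pointwise by the singular integral.

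\subsection{Radial kernels}
Let $K$ and $\hK$ be the radial jump kernels of $A$ and $\hA$, and let $\hI(r,r')$ be the radial kernel of $\hI$. Kernels with a hat refer to the measure $r'^{N+1}dr'$, and the others to $d\nu$. Put $r_<=\min(r,r')$ and $r_>=\max(r,r')$. For $|x|=r$, the mean of $|x-y|^{-2\mu}$ over the sphere $|y|=r'$ of $\R^n$ is
$r_>^{-2\mu}\,{}_2F_1(\mu,\mu+1-\frac n2;\frac n2;r_<^2/r_>^2)$. Hence each of $K$, $\hK$, $\hI$ has the form
\begin{equation}\label{e:ker}
r_>^{-\omega}\,\Phi(r_</r_>),\qquad\Phi(x)=\sum_{j\ge0}c_jx^{2j},\quad c_j>0,
\end{equation}
with $\omega=N+2s$, $N+2+2s$, $N+2-2s$ respectively. These kernels increase in $r_<$ and decrease in $r_>$. Since $y\mapsto\log\Phi(e^y)$ is convex,
\begin{equation}\label{e:ratio}
\text{for }r<R<r',\quad\hI(R,r')/\hI(r,r')\text{ is larger than $1$ and nonincreasing in }r'.
\end{equation}
We often use the following elementary fact. If $h\le0$ to the left of $x$, $h\ge0$ to the right of $x$, and $k$ is nondecreasing, then
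\begin{equation}\label{e:cheb}
\int hk\ge k(x)\int h .
\end{equation}

\subsection{Passing from dimension $N$ to $N+2$}
Bochner's relation (see \cite{DKK}) states that $A(x_1v)=x_1\hA v$ for radial $v$. We need a companion formula. For $\mu>0$ set
$$H_\mu w(r)=\int_0^1w(\tau r)\tau^{\mu-1}d\tau,\qquad Hw(r)=H_Nw(r)=r^{-N}\int_0^rw\,d\nu .$$

\begin{lemma}\label{l:shift}
For bounded radial $w\in C^{2s+\delta}$,
\begin{equation}\label{e:shift}
\hA Hw=HAw,\qquad Aw=\hA(w-2sHw)=\hA w-2sH_{N+2s}\hA w .
\end{equation}
If $w$ is radial and continuous, tends to $0$ at infinity, and $|Aw|\le C(1+r)^{-N-2s}$, then
\begin{equation}\label{e:shift2}
w-2sHw=\hI(Aw).
\end{equation}
\end{lemma}

\begin{proof}
Let $j_n(r)$ be the mean of $e^{ix_1}$ over the sphere of radius $r$ in $\R^n$. Then $j_n(k\,\cdot)$ is an eigenfunction of $(-\Delta)^s$ in $\R^n$ with eigenvalue $k^{2s}$, and $NHj_N=j_{N+2}$. Fourier inversion gives $\hA H=HA$ on radial Schwartz functions. The general case follows by cutting off and mollifying.

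By scaling, $\hA H=H_{N+2s}\hA$. Since $H_\mu=(r\partial_r+\mu)^{-1}$, we also have $H_{N+2s}=H(1-2sH_{N+2s})$. As $H$ is injective, $A=(1-2sH_{N+2s})\hA=\hA(1-2sH)$.

For mollified $w$, both sides of \eqref{e:shift2} vanish at infinity and have the same image under $\hA$, so they agree. Dominated convergence gives the general case.
\end{proof}

\subsection{Nodal domains}
The next lemma is the planar argument of \cite{FL,FLS}.

\begin{lemma}\label{l:nodal}
Let $w\in H^{2s}(\Rn)$ be radial, bounded and continuous, with at least three sign changes. Then there are disjoint nonempty sets $E_1,E_2,E_3$, each a union of components of $\{r:w(r)\ne0\}$, such that $w_i=w\one_{E_i}\in H^s$, $\int w_iAw>0$, and
$$\E(t_1w_1+t_2w_2)<t_1^2\int w_1Aw+t_2^2\int w_2Aw\qquad\text{for }(t_1,t_2)\ne(0,0).$$
\end{lemma}

\begin{proof}
Let $\bar w(r,y)$ be the Caffarelli--Silvestre extension \cite{CS}. It is continuous on the closed quadrant $r,y\ge0$. Choose $r_1<\dots<r_4$ where $w$ has alternating signs. By the Jordan curve theorem, $r_1,r_3$ and $r_2,r_4$ cannot both be joined within $\{\bar w\ne0\}$. So at least three components $\Omega_1,\Omega_2,\Omega_3$ of this set meet $\{y=0\}$. Let $E_i$ be their traces.

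Testing the extension problem with $\bar w\one_{\Omega_i}$ shows that this function has energy $\int w_iAw$. The energy of a function is at least the value of $\E$ at its trace, with equality only for extensions. Extensions are real analytic for $y>0$, whereas $\bar w\,(t_1\one_{\Omega_1}+t_2\one_{\Omega_2})$ vanishes on $\Omega_3$. So the inequality is strict.
\end{proof}

\subsection{Qualitative properties of decreasing solutions}

\begin{lemma}[Decay]\label{l:decay}
Let $V$ be radial with $|V-\eps|\le C_0(1+r)^{-\delta}$, where $\eps,\delta>0$. Let $w$ be radial with $(A+V)w=0$ and $\|w\|_2\le1$. Then $(1+r)^{N+2s}w$ lies in a compact subset of $C([0,\infty])$ depending only on $N,s,\eps,\delta,C_0$. Its value at infinity is $c\int w$, where $c=c(N,s,\eps)>0$.
\end{lemma}

\begin{proof}
By \cite[Lemmas C.1 and C.2]{FLS}, the kernel $\mathcal R$ of $(A+\eps)^{-1}$ is positive, radial, strictly decreasing and integrable, and $|x|^{N+2s}\mathcal R(x)\to c'>0$. The same lemmas give $|w|\le C(1+r)^{-N-2s}$ with a uniform constant. Thus $w=\mathcal R*h$, where $h=(\eps-V)w$ satisfies $|h|\le C(1+r)^{-N-2s-\delta}$. These convolutions are equicontinuous. Splitting the integral at $|y|=|x|/2$ gives $|x|^{N+2s}w(x)\to c'\int h=c'\eps\int w$, uniformly in $h$.
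\end{proof}

In the rest of this section, (f1)--(f3) hold and $u$ is a decreasing solution. We put
$$L=A-f'(u),\qquad Q(v)=\E(v)-\int f'(u)v^2,\qquad z=ru',\qquad\varphi=-u'/r .$$
Fix $\kappa>\|f'\|_\infty$. Since $f$ is Lipschitz, $u\in H^{1+2s}$ by iteration. Differentiating \eqref{e:f} and using Bochner's relation gives $\hA\varphi=f'(u)\varphi$ in $L^2(\R^{N+2})$. The kernels of $(A+\kappa)^{-1}$ and $(\hA+\kappa)^{-1}$ are positive, so $u>0$ and $\varphi>0$. By \cite[Lemma C.2]{FLS} and Lemma \ref{l:decay},
$$u\asymp(1+r)^{-N-2s},\qquad\varphi\le C(1+r)^{-N-2-2s}.$$
In particular $z\in L^2\cap L^\infty$ and $\varphi=\hI(f'(u)\varphi)$. Scaling and \eqref{e:shift} give
\begin{equation}\label{e:L}
Lu=-\psi(u),\qquad Lz=2sf(u),\qquad L\varphi=-2s\,r^{-N-2s}\,\Pi(r),
\end{equation}
where
$$\Pi(R)=\int_0^Rf'(u)\varphi\,r^{N+2s-1}dr .$$
The functions $u,z,\varphi$ are bounded and of class $C^{2s+\delta}$, and $u,z\in H^{2s}$.

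Since $Au(0)>0$, we have $\alpha<u(0)<\beta$. Define $r_\alpha$ and $r_\theta$ by $u(r_\alpha)=\alpha$ and $u(r_\theta)=\theta$, with $r_\theta=0$ if $u(0)\le\theta$.

\begin{lemma}[Supersolutions]\label{l:super}
Let $y\in\{u,-z,\varphi\}$ and $v\in H^s$. If $Ly\ge0$ on $\{v\ne0\}$, then $Q(v)\ge0$.
\end{lemma}

\begin{proof}
The ground state representation \cite{FS} gives $\E(v)\ge\int v^2\frac{Ay}{y+\eta}\ge\int f'(u)v^2\frac y{y+\eta}$ for $\eta>0$. Let $\eta\to0$.
\end{proof}

\begin{lemma}[Odd functions]\label{l:odd}
For each unit vector $e$, the operator $L$ is nonnegative on functions which are odd under reflection in $e^\perp$. Its kernel there is spanned by $\partial_eu$.
\end{lemma}

\begin{proof}
Put $h=f'(u)+\kappa$. The kernel of $(A+\kappa)^{-1}$ is strictly decreasing. So, on odd functions, $h^{1/2}(A+\kappa)^{-1}h^{1/2}$ has a positive kernel in the half-space $x\cdot e>0$. It has the positive eigenfunction $-h^{1/2}\partial_eu$ with eigenvalue $1$. By the Schur test and the Perron--Frobenius theorem, its norm is $1$ and this eigenvalue is simple.
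\end{proof}

\begin{lemma}[Poho\v zaev function]\label{l:poh}
Let $\varpi=2suf(u)+\psi(u)z$ and $P(R)=\int_0^R\varpi\,d\nu$. Then $P(\infty)=0$, $P\ge0$ on $[r_\theta,\infty)$, and $\varpi\le0$ on $[r_\alpha,\infty)$. Moreover $\E(u)=2^*\int F(u)$ and $Q(z)<0$.
\end{lemma}

\begin{proof}
By \eqref{e:L}, $\varpi=uLz-zLu$, so $P(\infty)=0$. Integration by parts gives
$$P(R)=R^N\int_0^{u(R)}\psi(t)\,dt+\int_0^Rk(u)\,d\nu,\qquad k(t)=2NF(t)-(N-2s)tf(t).$$
Thus $\int k(u)=0$, which is $\E(u)=2^*\int F(u)$. Hence $Q(z)=2s\int f(u)z=-2sN\int F(u)<0$.

By (f1) and (f2), $k'=4sf-(N-2s)\psi$ is first negative and then positive. As $k(0)=0$ and $\int k(u)=0$, the function $k(u(r))$ is first positive and then negative. So $\int_0^Rk(u)\,d\nu\ge0$, and $P(R)\ge0$ for $R\ge r_\theta$. Finally, both terms of $\varpi$ are nonpositive for $r\ge r_\alpha$.
\end{proof}

\section{A four-point inequality for Green functions}

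Let $W\ge0$ be bounded and radial, and let $\mathcal G(x,y)=\int_0^\infty e^{-t(A+W)}(x,y)\,dt$ be the Green function of $A+W$. We recall some standard consequences of the Feynman--Kac formula. The function $\mathcal G$ is symmetric, positive and continuous off the diagonal. It is bounded by the Riesz kernel, and comparable to it near the diagonal. It converges pointwise off the diagonal when $W$ converges boundedly almost everywhere.

Let $G(r,r')$ and $G_1(r,r')$ be the means of $\mathcal G(x,y)$ and of $\mathcal G(x,y)\frac{x\cdot y}{|x||y|}$ over $|x|=r$, $|y|=r'$. They are the kernels of $(A+W)^{-1}$ on radial functions and on the first angular sector. We use the same letters for the integral operators. By Bochner's relation, $G_1=rr'\hG>0$, where $\hG$ is the radial Green kernel of $\hA+W$.

\begin{proposition}\label{p:four}
Let $0<a<c$, and let $b,b'$ be distinct points of $(a,c)$. Suppose that $W$ vanishes in a neighbourhood of $[a,\max(b,b')]$, or in a neighbourhood of $[\min(b,b'),c]$. Then
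\begin{equation}\label{e:four}
\big(G(b,b')-G_1(b,b')\big)\,G(a,c)\le G(a,b)\,G(b',c).
\end{equation}
\end{proposition}

\begin{proof}
Suppose for a moment that $W$ has compact support in $(0,\infty)$. The Kelvin transform replaces $W$ by $r^{-4s}W(1/r)$ and $G(r,r')$ by $(rr')^{2s-N}G(1/r,1/r')$, and acts in the same way on $G_1$. It preserves \eqref{e:four}, up to exchanging $b$ and $b'$, and it exchanges the two hypotheses. By approximation, it is therefore enough to treat the first hypothesis for all bounded $W$. Approximating again, we may assume that $W$ is smooth and equals a positive constant near infinity.

For $d>0$ and small $\eta$, let $\rho_d\ge0$ be smooth with support $[d-\eta,d+\eta]$ and $\int\rho_d=1$. Then $G\rho_d$ is smooth and $O(r^{-N-2s})$.

\step{Step 1:} {\em Let $a<d$ and $t_\eta\to t>0$. Suppose that $w_0=tG(\cdot,a)-G(\cdot,d)$ takes both signs. Then, for small $\eta$, the function $w=G(t_\eta\rho_a-\rho_d)$ is positive on $\supp\rho_a$, is negative on $\supp\rho_d$, and changes sign at most twice.}

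If $s\le1/2$, then $G(r,r')\to\infty$ at the diagonal, and the two signs follow. If $s>1/2$, then $G$ is continuous on $(0,\infty)^2$ and $w\to w_0$ locally uniformly. By the maximum principle, $w$ attains its maximum on $\supp\rho_a$ and its minimum on $\supp\rho_d$. So $w_0(a)>0>w_0(d)$, and the signs follow again.

Suppose that $w$ changes sign at least three times. The functions of Lemma \ref{l:nodal} satisfy
$$\int w_i(t_\eta\rho_a-\rho_d)=\int w_iAw+\int Ww_i^2>0 .$$
So each $E_i$ meets, and hence contains, one of the two supports. This is impossible for three disjoint sets.

\step{Step 2:} {\em If $b'<b$, then $G(a,b)G(b',c)\le G(a,b')G(b,c)$.}

Otherwise there is $t>0$ such that $tG(\cdot,a)-G(\cdot,c)$ is negative at $b'$ and positive at $b$. Then $G(t\rho_a-\rho_c)$ has alternating signs at $a,b',b,c$, contrary to Step 1.

The left side of \eqref{e:four} is symmetric in $b,b'$. So from now on we may assume $a<b'<b<c$. The function $G1$ is bounded, continuous and positive. Put
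$$w=G(t_\eta\rho_a-\rho_{b'}),\qquad t_\eta=\frac{\int G\rho_{b'}}{\int G\rho_a}\longrightarrow t_0:=\frac{G1(b')}{G1(a)} .$$
Then $\int w=0$. The limit $w_0$ is nonzero and has integral zero, so Step 1 applies.

\step{Step 3:} {\em $w$ changes sign exactly once.}

Otherwise $\pm w=w_1-w_2+w_3$, where the $w_i\ge0$ are nonzero and supported in consecutive intervals $I_1,I_2,I_3$. By Step 1, one outer interval $I_j$ meets neither source. Let $I_k$ be the other outer interval. Testing the equation with $w_j$ gives
$$\iint K(r,r')\,w_j(r)\,(w_k-w_2)(r')\,d\nu\,d\nu=\E(w_j)+\int Ww_j^2>0 .$$
For $r\in I_j$, the kernel $K(r,\cdot)$ is smaller on $I_k$ than on $I_2$. Hence $\int w_k>\int w_2$, which contradicts $\int w=0$.

Consequently $w\ge0$ on $[0,a]$ and $w\le0$ on $[b',\infty)$. The function $\mu=Hw$ is nonnegative, and it is nonincreasing on $[b',\infty)$.

\step{Step 4:} {\em $-w(b)\le\hG\rho_{b'}(b)$.}

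The function $M=r^{N-2s}\mu=r^{-2s}\int_0^rw\,d\nu$ tends to zero at $0$ and at infinity. It attains a positive maximum at some $a'\le b'$. So $M(a')r^{2s-N}$ touches $\mu$ from above at $a'$. Since $0<N-2s<N+2-2s$, we have $\hA r^{2s-N}>0$. Therefore
$$HAw(a')=\hA\mu(a')>0 .$$
But $Aw=-Ww\le0$ on $[0,a-\eta]$. Hence $a'>a-\eta$, and $W=0$ on $[a',b]$ for small $\eta$.

Let $\xi=2s\mu-w=-r^{2s+1-N}M'$. Then $\xi(a')=0$, and \eqref{e:shift} gives
\begin{equation}\label{e:xi}
(\hA+W)\xi=\rho_{b'}-t_\eta\rho_a+2sW\mu .
\end{equation}
For $r>a'$, an integration by parts gives
$$\hA(\xi\one_{[0,a']})(r)=\int_0^{a'}\hK(r,r')r'^{2+2s}M'(r')\,dr'=\int_0^{a'}\big(M(a')-M(r')\big)\,\partial_{r'}\big(\hK(r,r')r'^{2+2s}\big)dr'\ge0 .$$
Consider $Y=\xi\one_{(a',\infty)}-\hG\rho_{b'}-2s\mu(b)$. By the last inequality and \eqref{e:xi},
$$(\hA+W)Y\le2sW\,(\mu-\mu(b))\le0\qquad\text{for }r>a'.$$
The function $Y$ is continuous, is negative on $[0,a']$, and has a nonpositive limit at infinity. It cannot have a positive maximum, so $Y\le0$. The inequality $Y(b)\le0$ is the assertion.

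\step{Step 5:} Let $\eta\to0$ in Step 4 and in $w(c)\le0$. We obtain
$$G(b,b')-t_0G(a,b)\le\frac{b'}bG_1(b,b')\le G_1(b,b'),\qquad t_0G(a,c)\le G(b',c).$$
Together these give \eqref{e:four}.
\end{proof}

\section{Oscillation of radial zero modes}

\begin{proof}[{\bf Proof of Theorem \ref{t:osc}}]
The solution $w$ is bounded and continuous, and belongs to $H^{2s}$. If it changed sign three or more times, Lemma \ref{l:nodal} would make $A+V$ negative on a two-dimensional radial space, contrary to (iii).

Suppose that $w$ changes sign exactly twice. Replacing $w$ by $-w$ if necessary, write $w=w_1-w_2+w_3$. Here the $w_i\ge0$ are nonzero and supported in $[0,r_1]$, $[r_1,r_2]$, $[r_2,\infty)$. Put $W=V^+$ and $U=V^-$, and let $G,G_1$ be the kernels for $A+W$. Define
$$\rho_i=Uw_i,\qquad y_i=U^{1/2}w_i,\qquad\Gamma_{ij}=\int\rho_i\,G\rho_j,\qquad B=\int\rho_2\,(G-G_1)\rho_2 .$$
The $\rho_i$ vanish outside $(R_1,R_2)$, and $W=0$ on this interval. Since $w=G(\rho_1-\rho_2+\rho_3)$ takes both signs, $\rho_2\ne0$ and $\rho_1+\rho_3\ne0$.

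\step{Claim:} $B>\Gamma_{12}+\Gamma_{23}$.

By (ii) and the Birman--Schwinger principle, $U^{1/2}G_1U^{1/2}\le1$. This operator has a positive kernel on $\{U>0\}$, and $y_2$ vanishes on a part of that set of positive measure. So $y_2$ is not an eigenfunction, and
$$\int\rho_2\,G_1\rho_2<\int y_2^2=-\int\rho_2w=\Gamma_{22}-\Gamma_{12}-\Gamma_{23}.$$
This proves the claim.

\step{Case 1:} $\rho_3=0$. Choose $c>r_2$ with $w(c)>0$, that is, $G\rho_2(c)<G\rho_1(c)$. Integrate \eqref{e:four} against $\rho_1(a)\rho_2(b)\rho_2(b')$. This gives $B\,G\rho_1(c)\le\Gamma_{12}\,G\rho_2(c)$. So $B<\Gamma_{12}$, contrary to the claim.

\step{Case 2:} $\rho_1=0$. Choose $a\in(0,r_1)$ with $w(a)>0$, and use the second hypothesis of Proposition \ref{p:four}. In the same way $B\,G\rho_3(a)\le\Gamma_{23}\,G\rho_2(a)$. So $B<\Gamma_{23}$, again a contradiction.

\step{Case 3:} $\rho_1\ne0$ and $\rho_3\ne0$. Integrating \eqref{e:four} in all four variables gives $B\Gamma_{13}\le\Gamma_{12}\Gamma_{23}$. By the claim,
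\begin{equation}\label{e:res}
\Gamma_{13}\big(\Gamma_{12}^{-1}+\Gamma_{23}^{-1}\big)<1 .
\end{equation}
We have $\int y_1^2=\Gamma_{11}-\Gamma_{12}+\Gamma_{13}$ and $\int y_3^2=\Gamma_{33}-\Gamma_{23}+\Gamma_{13}$. Hence, for $y=t_1y_1+t_3y_3\ne0$,
$$\int y^2-\int y\,U^{1/2}GU^{1/2}y=\Gamma_{13}(t_1-t_3)^2-\Gamma_{12}t_1^2-\Gamma_{23}t_3^2<0,$$
by \eqref{e:res} and the Cauchy--Schwarz inequality. So $U^{1/2}GU^{1/2}$ has two eigenvalues larger than $1$. By the Birman--Schwinger principle this contradicts (iii).
\end{proof}

\section{Morse index and nondegeneracy}

Throughout this section, (f1)--(f3) hold and $u$ is any decreasing solution.

\begin{proposition}\label{p:index}
The operator $L$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1u,\dots,\partial_Nu$.
\end{proposition}

Let $\lambda_2$ denote the second min-max value on radial functions. The main point is that $\lambda_2(L)>0$. We assume $\lambda_2(L)\le0$, and reach a contradiction in the next three subsections.

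\subsection{Raising the potential}
Let $\mathcal B$ be the set of measurable $\sigma:(0,\infty)\to[0,1]$ with $\sigma=1$ on $(r_\alpha,\infty)$. With the weak topology of $L^2(0,r_\alpha)$, it is convex, compact and metrizable. For $\sigma\in\mathcal B$ and $t\in[0,2]$ put
$$m=\frac{\psi(u)^+}u,\qquad\chi=\begin{cases}t\sigma,&t\le1,\\1-(2-t)(1-\sigma),&t\ge1,\end{cases}\qquad V_{\sigma,t}=-f'(u)+\chi m .$$

\begin{lemma}\label{l:fix}
There are $\sigma\in\mathcal B$, $t\in[0,2]$, $r_0>0$ and a sign-changing radial $w\in H^{2s}$ such that
$$(A+V_{\sigma,t})w=0,\qquad w\ge0\text{ on }[0,r_0],\qquad w\le0\text{ on }[r_0,\infty),$$
and
\begin{equation}\label{e:fix}
\sigma w=-\zeta u\quad\text{a.e. on }(0,r_\alpha),\qquad\text{where}\quad\zeta(r)=\inf_{r'\ge r}\frac{w^-(r')}{u(r')} .
\end{equation}
\end{lemma}

\begin{proof}
We first check that $V=V_{\sigma,t}$ satisfies (i) and (ii) of Theorem \ref{t:osc}. Since $V\ge-f'(u)$, Lemma \ref{l:odd} gives (ii). On $(0,r_\theta)$ we have $V=-f'(u)$. By (f3) and $f'(\theta)>0$, it can change sign there only from positive to negative. On $(r_\theta,r_\alpha)$ we have $V\le-g(u)<0$. On $(r_\alpha,\infty)$ the function $\chi$ is constant, and
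$$V=-m\big(f(u)/\psi(u)+1-\chi\big).$$
By (f2), this can change sign only from negative to positive. So (i) holds. Also $|V-\eps|\le Cu^\gamma$ uniformly in $\sigma,t$.

The number $\lambda_2(A+V_{\sigma,t})$ is continuous and nondecreasing in $t$, and is nonpositive at $t=0$. It is positive at $t=2$, because $V_{\sigma,2}\ge-g(u)$ and $A-g(u)$ has the simple, isolated lowest eigenvalue $0$, with eigenfunction $u$. So it vanishes at some $t$.

For such $t$, each nonzero radial kernel element is orthogonal to the positive ground state. By Theorem \ref{t:osc} it changes sign exactly once. The two sign patterns split the unit sphere of the radial kernel into two disjoint nonempty closed sets. So this kernel has dimension one. Let $w_\sigma$ be its unit element which is nonnegative before the sign change.

This function does not depend on the choice of $t$. Indeed, let $\lambda_2$ vanish at $t_1<t_2$, with quadratic forms $Q_1\le Q_2$. The span of the first two eigenfunctions at $t_2$ contains $v\ne0$ orthogonal to the ground state at $t_1$. Then $0\le Q_1(v)\le Q_2(v)\le0$, so $v$ lies in both kernels.

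Let $\sigma_n\to\sigma$ in $\mathcal B$. Along a subsequence, the corresponding $t_n$ converge to some $t$. The potentials converge weakly-$*$ and tend to $\eps$ uniformly at infinity. By the Rellich theorem, the forms converge in norm on $H^s$, so $\lambda_2(A+V_{\sigma,t})=0$. By Lemma \ref{l:decay}, $w_{\sigma_n}/u$ is precompact in $C([0,\infty])$, and its only possible limit is $w_\sigma/u$. Hence $w_\sigma/u$, and the associated function $\zeta_\sigma$, depend continuously on $\sigma$ in the uniform norm.

Now consider the set-valued map
$$\sigma\longmapsto\{\sigma'\in\mathcal B:\ \sigma'w_\sigma=-\zeta_\sigma u\text{ a.e. on }(0,r_\alpha)\}.$$
Its values are convex, and nonempty because $0\le\zeta_\sigma u\le w_\sigma^-$. Its graph is closed. The Kakutani--Fan--Glicksberg theorem gives a fixed point.
\end{proof}

We fix these objects. The function $\zeta$ is continuous, bounded and nondecreasing, and it vanishes on $[0,r_0]$.

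\begin{lemma}\label{l:r0}
We have $r_\theta<r_0<r_\alpha$, and
\begin{equation}\label{e:stable}
\hI\big(f'(u)\varphi\one_{(r_0,r_\alpha)}\big)<\varphi\quad\text{on }[r_0,r_\alpha].
\end{equation}
\end{lemma}

\begin{proof}
Testing the equation with $w^\pm$ gives $Q(w^\pm)\le\E(w^+,w^-)<0$. We apply Lemma \ref{l:super} and \eqref{e:L}. The choice $y=u$ excludes $r_0\le r_\theta$, and $y=-z$ excludes $r_0\ge r_\alpha$. In particular $f'(u)>0$ on $[r_0,r_\alpha]$. By (f3), $f'(u)$ is first nonpositive and then positive on $(0,r_0)$, the first part being possibly empty. So $\Pi(r_0)\le0$ would force $\Pi\le0$ on $(0,r_0)$, which the choice $y=\varphi$ excludes. Thus $\Pi(r_0)>0$.

Let $r\in[r_0,r_\alpha]$, and split the integral $\varphi(r)=\hI(f'(u)\varphi)(r)$. On $(0,r_0)$, the weight $\hI(r,r')r'^{2-2s}$ is increasing. By \eqref{e:cheb} and $\Pi(r_0)>0$, this interval contributes a nonnegative amount. On $(r_\alpha,\infty)$, the function $f'(u)\varphi r'=-(f(u))'$ has integral zero, and is first positive and then nonpositive. The weight $\hI(r,r')r'^N$ is strictly decreasing there, by \eqref{e:ker}. So this interval contributes a positive amount.
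\end{proof}

\subsection{The case $t\le1$}
Let $d=2s(f/\psi)(u(r_0))>0$, and put
$$v=z+du,\qquad h=Lv=2sf(u)-d\psi(u).$$
By (f1) and (f2), $h>0$ on $[0,r_0)$ and $h<0$ on $(r_0,\infty)$.

Let $\tilde\zeta=-\chi w/u$. By \eqref{e:fix}, $\tilde\zeta=t\zeta$ on $(0,r_\alpha)$, while $\tilde\zeta=tw^-/u\ge t\zeta$ on $(r_\alpha,\infty)$. In particular $\chi w=0$ on $(0,r_0)$, and $Lw=\psi(u)\tilde\zeta$. Since $L$ is self-adjoint, $\int wh=\int\tilde\zeta\psi(u)v$. Moreover $\psi(u)v+uh=\varpi$. Lemma \ref{l:poh} now gives
$$0<\int w^+h\le\int(1-\chi)wh=\int\tilde\zeta\,\varpi\le t\int\zeta\,\varpi=-t\int_{r_0}^\infty P\,d\zeta\le0 .$$
This is a contradiction.

\subsection{The case $t>1$}
Put $\tau=2-t\in[0,1)$ and $\Lambda=w^--\zeta u\ge0$. For $c\ge0$ let $w_c=w+cu$. Since $Au=g(u)u$ and $f'(u)=g(u)+m$ for $r>r_0$, condition \eqref{e:fix} gives
\begin{equation}\label{e:wc}
Aw_c=g(u)w_c-\tau m\Lambda\one_{(r_0,r_\alpha)}\qquad\text{for }r>r_0 .
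\end{equation}
The function $\Lambda$ does not vanish identically on $(r_0,r_\alpha)$. Otherwise, testing \eqref{e:wc} for $c=0$ with $w^-$ would give $\E(w^-)-\int g(u)(w^-)^2=\E(w^+,w^-)<0$, whereas $A-g(u)\ge0$.

Call a component $(\ell,R)$ of $\{\Lambda>0\}$ a {\em gap}; here $r_0\le\ell<R\le\infty$. On a gap, $\zeta$ equals a constant $c$, and
\begin{equation}\label{e:gap}
w_c\ge-\Lambda\ \text{ on }[0,\ell],\qquad w_c=-\Lambda\ \text{ on }(\ell,R),\qquad w_c\le0\ \text{ on }[\ell,\infty).
\end{equation}
If $R<\infty$, then $w_c(R)=\Lambda(R)=0$. Call the gap {\em good} if $\int_0^Rw_c\,d\nu\ge0$.

\step{Claim 1:} {\em Let $\ell_0=\inf\{\Lambda>0\}<r_\alpha$. There is $R_0\in(\ell_0,\infty]$ such that every gap meeting $(0,R_0)$ is good and contained in $(0,R_0)$.}

Let $c_0=\zeta(\ell_0)$. Then $w_{c_0}\ge0$ on $[0,\ell_0]$, and its integral over this interval is positive. If no gap starts at $\ell_0$, then $\Lambda$ has zeros $R_0>\ell_0$ arbitrarily close to $\ell_0$. By continuity of $\zeta$, all gaps in $(\ell_0,R_0)$ are good once $R_0$ is close enough.

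Suppose now that $(\ell_0,R)$ is a gap. We show that it is good, and take $R_0=R$. If $R=\infty$, the infimum defining $\zeta$ is not attained in the gap. Thus $w/u\to-c_0$ at infinity, and Lemma \ref{l:decay} gives $\int w_{c_0}=0$.

Let $R<\infty$. The functions $w^-/u$, $\zeta$ and $\Lambda$ are locally H\"older continuous. So the right side of \eqref{e:wc} is H\"older continuous near $R$, and it vanishes at $R$. We may therefore evaluate the equation at $R$. By \eqref{e:gap} and \eqref{e:cheb},
$$0=\int_0^\infty K(R,\cdot)\,w_{c_0}\,d\nu\le\int_0^RK(R,\cdot)\,w_{c_0}\,d\nu\le K(R,\ell_0)\int_0^Rw_{c_0}\,d\nu .$$
This proves Claim 1.

\step{Claim 2:} {\em Let $r<r_\alpha$ belong to a good gap $(\ell,R)$, and let $S=\min(R,r_\alpha)$. Then}
\begin{equation}\label{e:sub}
\Lambda(r)\le\hI\big(f'(u)\Lambda\one_{(r_0,S)}\big)(r).
\end{equation}

Let $c$ be the value of $\zeta$ on the gap. Put $\rho=Aw_c$ and $\xi=2sHw_c-w_c$, so that $\xi=-\hI\rho$ by \eqref{e:shift2}. Since $w_c<0$ in the gap,
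$$r^N\xi(r)\ge r^N\Lambda(r)+2s\int_0^Rw_c\,d\nu .$$
The last term is nonnegative, and equals $R^N\xi(R)$ if $R<\infty$.

If $R\ge r_\alpha$, put $D=\hI(r,\cdot)$. If $R<r_\alpha$, put
$$D=\hI(r,\cdot)-\vartheta\,(R/r)^N\,\hI(R,\cdot),$$
with $\vartheta$ chosen so that $D(r_\alpha)=0$. By \eqref{e:ratio}, $0<\vartheta<1$. In both cases
\begin{equation}\label{e:D}
\Lambda(r)\le-\int_0^\infty D(r')\rho(r')\,r'^{N+1}dr',\qquad D\le\hI(r,\cdot).
\end{equation}
On $(0,r)$, the function $D$ is nonnegative and nondecreasing. In the second case this holds because, by \eqref{e:ker},
$$D(r')=r^{-N}\sum_jc_jr'^{2j}\big(r^{2s-2-2j}-\vartheta R^{2s-2-2j}\big).$$
We estimate the integral in \eqref{e:D} on four intervals.

(a) On $(0,r_0)$ we have $\rho=Aw+cf(u)\ge Aw=-V_{\sigma,t}w$. The last function is first nonpositive and then nonnegative on this interval. Its integral against $d\nu$ is nonnegative, as one sees by letting $\eta\to0$ in $\E(w,\min(w^+/\eta,1))\ge0$. So \eqref{e:cheb}, with the weight $r'^2D$, gives $\int_0^{r_0}D\rho\,r'^{N+1}dr'\ge0$.

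(b) On $(r_0,\ell)$ we have $g(u)>0$. By \eqref{e:wc} and \eqref{e:gap}, $-\rho\le(g(u)+\tau m)\Lambda\le f'(u)\Lambda$. Since $0\le D\le\hI(r,\cdot)$, we get $-D\rho\le\hI(r,\cdot)f'(u)\Lambda$.

(c) On $(\ell,S)$ we have $0\le-\rho=(g(u)+\tau m)\Lambda\le f'(u)\Lambda$. So the bound in (b) holds again.

(d) On $(S,\infty)$ we have $D\rho\ge0$. Indeed, \eqref{e:wc}, \eqref{e:gap} and \eqref{e:ratio} show that both factors are nonpositive on $(S,r_\alpha)$ and nonnegative on $(r_\alpha,\infty)$.

Adding these estimates proves Claim 2.

\medskip
Let $C>0$ be the maximum of $\Lambda/\varphi$ on $[r_0,\min(R_0,r_\alpha)]$. By the two claims, continuity and \eqref{e:stable},
$$\Lambda\le C\,\hI\big(f'(u)\varphi\one_{(r_0,r_\alpha)}\big)<C\varphi$$
on this compact interval. This contradicts the definition of $C$.

\subsection{Proof of Proposition \ref{p:index} concluded}
Both cases are impossible, so $\lambda_2(L)>0$. Since $Q(z)<0$, the operator $L$ has one negative radial eigenvalue and no radial kernel.

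Let $v$ be an eigenfunction with negative eigenvalue, or a kernel element orthogonal to all $\partial_iu$. By Lemma \ref{l:odd}, its odd part with respect to every hyperplane through the origin vanishes. So $v$ is radial, and the proposition follows. \qed

\section{Global uniqueness}

We show that every solution is a strict local minimum on the Poho\v zaev set, and that only one such minimum can exist. This principle is a form of the mountain pass lemma; see \cite{XZZ} for a recent use on the Nehari manifold. The reduction by dilations comes from Berestycki and Lions \cite{BL}.

\begin{proof}[{\bf Proof of Theorem \ref{t:gen}}]
The spectral statements are Proposition \ref{p:index}. If $F(\beta)\le0$, then $F\le0$ on $[0,\beta]$, and Lemma \ref{l:poh} excludes solutions. Assume $F(\beta)>0$.

Extend $f$ affinely to a $C^1$ function on $\R$. Equip $H^s_{\rm rad}$ with the norm $\|v\|^2=\E(v)+\kappa\|v\|_2^2$, where $\kappa>\|f'\|_\infty$. The functionals $\mathcal F(v)=\int F(v)$ and $E=\frac12\E-\mathcal F$ are $C^2$, with bounded second derivatives. Let $\mathcal C$ be the convex set of nonincreasing $v\in H^s_{\rm rad}$ with $0\le v\le\beta$, and put
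$$\mathcal O=\{v\in\mathcal C:\mathcal F(v)>0\},\qquad\mathcal M=\{v\in\mathcal O:\E(v)=2^*\mathcal F(v)\}.$$
The set $\mathcal O$ is nonempty: take $v=\beta$ on a large ball, cut off in a layer of width one. All decreasing solutions lie in $\mathcal M$. Each $v\in\mathcal O$ has a unique dilate $\pi(v)\in\mathcal M$, which depends continuously on $v$, and
$$E(\pi(v))=J(v):=\frac sN\,\E(v)^{\frac N{2s}}\,\big(2^*\mathcal F(v)\big)^{1-\frac N{2s}} .$$
At points of $\mathcal M$ we have $J=E=\frac sN\E$ and $\nabla J=\nabla E$.

\step{Step 1:} {\em A descent map.}

Fix $b>\inf_{\mathcal M}E$ and let $\mathcal M_b=\mathcal M\cap\{E\le b\}$. Since $F(t)\le-\frac\eps4t^2+Ct^{2^*}$ on $[0,\beta]$, the Sobolev inequality gives
$$\frac1{2^*}\E(v)+\frac\eps4\|v\|_2^2\le C\E(v)^{2^*/2}\qquad\text{on }\mathcal M .$$
So $\mathcal M_b$ is bounded and closed, and $\mathcal F$ is bounded away from zero on it. Hence $J''$ is bounded in a uniform neighbourhood of $\mathcal M_b$.

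Next, $v-\nabla E(v)=(A+\kappa)^{-1}(f(v)+\kappa v)$ lies in $\mathcal C$ if $v$ does. Indeed, $f(t)+\kappa t$ increases from $0$ to $\kappa\beta$ on $[0,\beta]$, and convolution preserves the class of nonnegative radial nonincreasing functions. Therefore, for small $\delta>0$, the map $T(v)=\pi(v-\delta\nabla E(v))$ is continuous from $\mathcal M_b$ to itself, and
\begin{equation}\label{e:descent}
E(Tv)\le E(v)-\frac\delta2\|\nabla E(v)\|^2 .
\end{equation}

\step{Step 2:} {\em Every orbit $v_n=T^nv$ is precompact, and its limit points are decreasing solutions.}

By \eqref{e:descent}, $\nabla E(v_n)\to0$. We have $v_n\le\min(\beta,Cr^{-N/2})$ and $|f(t)+\eps t|\le Ct^{1+\gamma}$. By Helly's theorem and dominated convergence, $f(v_n)+\eps v_n$ is precompact in $L^2$. Since $(A+\eps)v_n=f(v_n)+\eps v_n+o(1)$ in $H^{-s}$, the assertion follows. In particular a decreasing solution exists.

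\step{Step 3:} {\em For each decreasing solution $u\in\mathcal M_b$, there is a neighbourhood of $u$ in $\mathcal M_b$ whose orbits converge to $u$.}

By \eqref{e:L}, the radial functions $v$ with $\int f(u)v=0$ form the $Q$-orthogonal complement of $z$. Since $Q(z)<0$ and $\lambda_2(L)>0$, the form $Q$ is coercive on this complement. If $u+v\in\mathcal M$, expanding the constraint gives $(2-2^*)\int f(u)v=O(\|v\|^2)$. Hence there are $c,\varrho>0$ such that
$$E(u+v)\ge E(u)+c\|v\|^2\qquad\text{if }u+v\in\mathcal M,\ \|v\|\le\varrho .$$
By nondegeneracy, we may assume that this ball contains no other solution. Choose $\varrho'<\varrho$ so that $T$ maps the $\varrho'$-ball about $u=Tu$ into the $\varrho$-ball. Then
$$\{v\in\mathcal M_b:\ \|v-u\|<\varrho',\ E(v)<E(u)+c\varrho'^2\}$$
is invariant under $T$. By Step 2, its orbits converge to $u$.

By Steps 2 and 3, the basins of attraction of the solutions partition $\mathcal M_b$ into open sets.

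\step{Step 4:} {\em Any two decreasing solutions $u_0,u_1$ are joined by a path in $\mathcal M$.}

For $\tau\in[0,1]$, define the radial nonincreasing function $u_\tau$ by
$$|\{u_\tau>t\}|=(1-\tau)|\{u_0>t\}|+\tau|\{u_1>t\}|,\qquad t>0 .$$
It is continuous in $\tau$ in $L^1$, hence in $L^2$. The layer cake formula gives $\mathcal F(u_\tau)=(1-\tau)\mathcal F(u_0)+\tau\mathcal F(u_1)>0$. As $\mathcal F$ is continuous on $L^2$, the functions $e^{\eta\Delta}u_\tau$ form a path in $\mathcal O$ for small $\eta>0$. Its ends are joined to $u_0$ and $u_1$ in $\mathcal O$ by letting $\eta$ decrease to $0$. Now apply $\pi$.

For large $b$, this path lies in $\mathcal M_b$. Being connected, it lies in a single basin. Hence $u_0=u_1$.
\end{proof}

\section{The double-power equation}

\begin{proof}[{\bf Proof of Theorem \ref{t:main}}]
Put $a=p-2$ and $b=q-2$, so that $g(t)=t^a-t^b-\eps$ and $\psi(t)=t(at^a-bt^b)$. Let $\theta=(a/b)^{1/(b-a)}$ and $\eps_0=\max_{t>0}(t^a-t^b)=\frac{b-a}b\theta^a$.

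Since $\eps<\eps_*$, the primitive $F$ takes positive values. Hence $\eps<\eps_0$, the function $g$ has exactly two positive zeros $\alpha<\theta<\beta$, and $F(\beta)>0$. This gives (f1) and the signs in (f2). The function $f'$ first increases and then decreases, so (f3) holds.

With $\partial=t\frac d{dt}$ we have $f/\psi=g/\partial g$. Its derivative has the sign of
$$(\partial g)^2-g\,\partial^2g=t^b\big[\eps a^2t^{a-b}+(b-a)^2t^a-\eps b^2\big].$$
The bracket is affine in $\eps$, and positive at $\eps=0$. At $\eps=\eps_0$, with $x=t/\theta$, it equals
$$(b-a)\theta^a\big[ax^{a-b}+(b-a)x^a-b\big],$$
which is nonnegative by the weighted arithmetic--geometric mean inequality. So the bracket is positive for $0<\eps<\eps_0$, and (f2) holds.

By \cite[Lemma 2.2 and Theorem 1.2]{BM}, every solution of \eqref{P} is classical, and is radial and decreasing about some point. At its maximum $f(u)=Au>0$, so $u<\beta$. Thus it is a translate of a decreasing solution. Theorem \ref{t:gen} gives existence, uniqueness and the spectral statements.

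Finally, modify $t^{p-1}-t^{q-1}$ to a $C^1$ function which vanishes for $t\le0$ and is affine for $t\ge1$. The radial linearization at $u_\eps$ is invertible. So the implicit function theorem gives a local $C^1$ curve of nonzero solutions in $H^s_{\rm rad}$. Testing with $u^-$ and $(u-1)^+$ shows that $0\le u\le1$ along this curve. These functions therefore solve \eqref{P}, and by uniqueness the curve is $\eps\mapsto u_\eps$.
\end{proof}

\end{document}
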